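\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mythm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\newtheorem{crl}[prp]{Corollary}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cC{\mathcal C}\def\cJ{\mathcal J}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cU{\mathcal U}\def\cW{\mathcal W}\def\cZ{\mathcal Z}
\def\fd{\mathfrak d}
\def\al{\alpha}\def\be{\beta}\def\de{\delta}\def\ep{\varepsilon}\def\io{\iota}
\def\la{\lambda}\def\om{\omega}\def\ze{\zeta}\def\Om{\Omega}\def\Ups{\Upsilon}
\def\db{\bar\partial}\def\lra{\longrightarrow}
\def\SW{\mathrm{SW}}\def\sgn{\operatorname{sgn}}\def\Hom{\operatorname{Hom}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\vol{\mathrm{vol}}

\begin{document}
\title{The Real Gromov Invariant of Symplectic Four-Manifolds:\\
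Signs, Multiple Tori, and the Seiberg--Witten Correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We define a signed count of real pseudoholomorphic curves in a symplectic four-manifold
with an anti-symplectic involution and prove that it equals the real Seiberg--Witten
invariant, over $\Z$ whenever the relevant determinant line bundle is orientable.
This establishes the correspondence anticipated by Gayet and by Tian--Wang, for all classes
on minimal manifolds and under the usual condition on exceptional spheres in general.
The proof involves no gluing of vortices. We also show that only three of the eight types
of tori in Taubes's Gromov invariant occur.
\end{abstract}

\tableofcontents

\section{Introduction}

A real symplectic manifold is a symplectic manifold $(X,\om)$ with an involution $\phi$
such that $\phi^*\om=-\om$. In dimension four, the $\phi$-invariant solutions of the
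Seiberg--Witten equations define the real Seiberg--Witten invariants \cite{Ga,TW,Ba}.
The linearized equations have no complex structure, so integer invariants depend on
orienting a determinant line bundle of real Fredholm operators, in the sense of~\cite{Zi}.
These integers contain information that is lost modulo~2; they and the closely related
real degree distinguish exotic involutions and exotic embedded surfaces \cite{Mi,Ba,JT}.

Taubes \cite{Ta} identified the usual Seiberg--Witten invariants of a symplectic
four-manifold with a count of pseudoholomorphic curves. A real version of this theorem was
proposed by Gayet \cite[Introduction]{Ga} and by Tian--Wang \cite[Section~1]{TW}.
Gayet deduced the existence of real curves from the non-vanishing of real invariants,
and the invariant of the canonical spin$^c$ structure is known \cite{Ga,JT}.
To our knowledge, the curve count on the other side of the correspondence has not been
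defined. The invariants of \cite{We} count rational curves, and the all-genus orientations
of \cite{GZ} require odd complex dimension. One needs signs for possibly disconnected real
curves of any genus and a rule for multiply covered real tori. The latter is harder than
in \cite{TaC}, because a real torus can bifurcate in codimension one along covers of every degree.

This paper supplies both and proves the correspondence. Section~\ref{def_sec} defines the
count and states Theorems~\ref{main_thm} and~\ref{tori_thm}. Section~\ref{conc_sec} outlines
the argument and compares it with earlier work. Section~\ref{lin_sec} concerns linear
operators on tori. Section~\ref{an_sec} contains the analysis of the Seiberg--Witten
equations, and Section~\ref{dfm_sec} completes the proof by deforming the almost complex structure.

\section{The real Gromov invariant}\label{def_sec}

\subsection{Notation and terminology}

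Throughout, $(X,\om,\phi)$ is a closed real symplectic four-manifold with $X/\phi$ connected.
We allow $X$ to have two components interchanged by~$\phi$. Let $\cJ$ be the contractible
space of $\om$-compatible almost complex structures $J$ with $\phi^*J=-J$; each determines
a metric. A Real structure on a complex vector bundle is an antilinear involution
covering~$\phi$. Sections, connections, and operators compatible with it are called Real.
We fix a Real Hermitian line bundle $E$, denote by $A\in H_2(X;\Z)$ the Poincar\'e dual
of $c_1(E)$, and set
$$d(A)=\tfrac12\big(A\cdot A+\langle c_1(X),A\rangle\big).$$
We assume that $d(A)\ge0$ and fix a $\phi$-invariant set $P\subset X$ of $d(A)$ points.

\medskip\noindent{\bf\emph{The equations.}}
A configuration consists of a Real unitary connection $\nabla$ on~$E$, with curvature~$F$,
and a Real spinor $\psi=(\al,\be)\in\Om^{0,0}(E)\oplus\Om^{0,2}(E)$.
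With Taubes's perturbation, the Seiberg--Witten equations are
\begin{equation}\label{SW_e}
\db\al+\db^*\be=0,\qquad i\Lambda F=\frac{1-|\al|^2+|\be|^2}{2\ep^2},\qquad
F^{0,2}=\frac{\bar\al\be}{2\ep^2},
\end{equation}
where $\ep>0$ is small and $\Lambda$ is the contraction with~$\om$.
We consider the solutions with $\al|_P=0$, modulo Real gauge transformations.

\medskip\noindent{\bf\emph{Orientations.}}
Let $\cL(E)$ be the space of Real differential operators
$$L\colon\Om^{0,1}\oplus\Om^{0,0}(E)\oplus\Om^{0,2}(E)\lra
\Om^{0,0}\oplus\Om^{0,2}\oplus\Om^{0,1}(E)$$
which, for some $J\in\cJ$, differ from $-(\db^*+\db)\oplus(\db+\db^*)$ by terms of order zero
and a first-order operator from $\Om^{0,0}(E)$ to $\Om^{0,2}$. These operators are elliptic,
since their symbols are block triangular. We always restrict $L$ to Real sections and add to it
the evaluation $\Om^{0,0}(E)\lra\bigoplus_{p\in P}E_p$. It is then Fredholm of index~0
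between suitable Sobolev completions. The gauge-fixed linearization of~\eqref{SW_e}
belongs to $\cL(E)$; see the proof of Proposition~\ref{base_prp}.

The space $\cL(E)$ is contractible, so its determinant line bundle has two orientations.
If the Real gauge group preserves them, we choose one and count in~$\Z$; otherwise, we count
in~$\Z_2$. The first case occurs, for instance, if $X$ is connected, $b_1(X)=0$,
$b_+(X)\equiv3$ mod~4, and $P=\emptyset$. The determinant line of an invertible
$L\in\cL(E)$ has a canonical orientation; comparing it with the chosen one defines $\sgn L=\pm1$.

The real Seiberg--Witten invariant $\SW_\phi(E,P)$ is the signed count of solutions
of~\eqref{SW_e} with $\al|_P=0$, for small $\ep$ and after a generic perturbation.
For $P=\emptyset$, this is the count of \cite{TW,Ba}. In general, it is the pairing of
the moduli space with the Euler class of the Real part of $\bigoplus_{p\in P}E_p$.
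If the anti-invariant part of $H^2_+(X)$ has dimension one, it is taken in the chamber
determined by~$\om$.

\medskip\noindent{\bf\emph{Cycles.}}
Let $\cZ(J)$ be the set of $\phi$-invariant effective $J$-holomorphic cycles in the class~$A$
whose support contains~$P$. It is compact in the topology of currents.
A \emph{real curve} is a $\phi$-invariant closed embedded symplectic surface $C$ with $C/\phi$
connected. It is a \emph{real torus} if its components are tori of square zero.
Denote by $\cC(C)$ the contractible space of Real triples consisting of a complex structure
on~$C$, a complex structure on its symplectic normal bundle~$N$, and a real-linear
Cauchy--Riemann operator $D$ on~$N$. If $C$ is $J$-holomorphic, its normal operator is an
element of $\cC(C)$. An operator on a torus $\C/\Pi$ is \emph{$m$-nondegenerate} if its
pullback to $\C/m!\,\Pi$ is injective on all sections, Real or not.

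A cycle $Z=\sum m_iC_i\in\cZ(J)$ is \emph{nondegenerate} if the $C_i$ are disjoint real curves,
each $C_i$ contains $d([C_i])$ points of~$P$, and the normal operators $D_i$ satisfy the following:
\begin{itemize}[leftmargin=*]
\item if $m_i=1$, then $D_i$ is invertible on the Real sections vanishing on $P\cap C_i$;
\item if $m_i>1$, then $C_i$ is a real torus and $D_i$ is $m_i$-nondegenerate.
\end{itemize}
In the second case, $C_i$ is \emph{elliptic} if $D_i$ can be joined to a complex-linear
operator through $m_i$-nondegenerate elements of $\cC(C_i)$; otherwise it is \emph{hyperbolic}.
A nondegenerate cycle is \emph{admissible} if all its components with $m_i>1$ are elliptic.

\subsection{Signs and main statements}\label{sign_subs}

A \emph{model} for an admissible cycle $Z$ is a structure $J_0\in\cJ$ such that a neighborhood
of each $C_i$ is equivariantly biholomorphic to a neighborhood of the zero section in a Real
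holomorphic line bundle $(N_i,\db_{N_i})$, and
\begin{itemize}[leftmargin=*]
\item if $m_i=1$, the bundle $N_i(-P\cap C_i)$ has no cohomology;
\item if $m_i>1$, the operator $\db_{N_i}$ is joined to $D_i$ through $m_i$-nondegenerate operators.
\end{itemize}
Models exist. The bundle $N_i(-P\cap C_i)$ has degree $g-1$ on each genus~$g$ component,
and a component of the real Picard variety is not contained in the theta divisor.
The total space of $N_i$ has a Real K\"ahler form near the zero section agreeing with $\om$
along~$C_i$, and the equivariant symplectic neighborhood theorem applies.

Suppose more generally that $Z$ is holomorphic for a structure $J_0\in\cJ$ which is integrable
near~$Z$. It determines a Real line bundle $\cO(Z)$ with a Real section $s$ and an operator
$\db$ such that $\db s=0$: the bundle is holomorphic near $Z$ and trivialized by $s$ elsewhere.
Given a Real isomorphism $\cO(Z)\approx E$, consider the sequence
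\begin{gather}\label{K_e}
K_Z\colon\quad\Om^{0,0}\lra\Om^{0,1}\oplus\Om^{0,0}(E)\lra\Om^{0,2}\oplus\Om^{0,1}(E)
\lra\Om^{0,2}(E),\\
\de(x,y)=\big(-\db x-s^{-1}\db^2y,\ sx+\db y\big).\notag
\end{gather}
The term $s^{-1}\db^2y$ has order one and is taken to be zero near~$Z$, where $\db^2=0$.
The Leibniz rule and $\db s=0$ give $\de^2=0$, even though $J_0$ is not integrable.
Away from~$Z$, this elliptic complex is contracted by $(x,y)\mapsto(s^{-1}y,0)$.
Near~$Z$, it is the Dolbeault cone of $s\colon\cO\lra\cO(Z)$. Its cohomology is therefore
$H^*(\cO_Z(Z))$. Let $L_Z\in\cL(E)$ be the operator $\de+\de^*$ from the second and fourth terms
of~\eqref{K_e} to the first and third.

If $J_0$ is a model, then $L_Z$ is invertible. Indeed, for $m_i>1$ the sheaf
$\cO_{m_iC_i}(m_iC_i)$ is the sum of the nontrivial degree~0 bundles $N_i,\ldots,N_i^{m_i}$;
for $m_i=1$, the evaluation on $H^0(N_i)$ is an isomorphism and $H^1(N_i)=0$.
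The sign of $L_Z$ does not depend on the metric on~$E$ or, by our convention on counting,
on the isomorphism $\cO(Z)\approx E$. We define
\begin{equation}\label{sign_e}
\sgn(Z,J)=\sgn L_Z\cdot\prod_{m_i=1}(-1)^{\mathrm{sf}(D_i,\db_{N_i})},
\end{equation}
where sf is the mod~2 spectral flow along a path in $\cC(C_i)$, on the Real sections vanishing
on $P\cap C_i$. If $\cO(Z)\not\approx E$ as Real bundles, we set $\sgn(Z,J)=0$.

\begin{mythm}\label{main_thm}
Suppose that $A\cdot e\ge-1$ for every class $e$ of an embedded symplectic sphere of square~$-1$.
For generic $J\in\cJ$, the set $\cZ(J)$ is finite and consists of nondegenerate cycles.
The sign~\eqref{sign_e} does not depend on the model, and
$$\SW_\phi(E,P)=\sum_{Z\in\cZ(J)\ \mathrm{admissible}}\sgn(Z,J).$$
\end{mythm}

We call the right-hand side the \emph{real Gromov invariant}. The hypothesis is vacuous
if $X$ is minimal. Since every nonzero term is $\pm1$, we obtain the following lower bound.

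\begin{crl}
The real Gromov invariant is independent of the generic~$J$. If it is integer-valued, there
are at least $|\SW_\phi(E,P)|$ admissible real cycles $Z$ with $\cO(Z)\approx E$
for every generic~$J$.
\end{crl}

Ellipticity can be read off from four signs. An invertible real-linear Cauchy--Riemann operator
on a degree~0 line bundle over a torus has a sign, given by its mod~2 spectral flow to
an invertible complex-linear one. Taubes \cite{TaC} divides tori into eight types according to
the signs of $D\otimes\io$, where $\io$ runs over the four real line bundles.

\begin{mythm}\label{tori_thm}
If the four operators $D\otimes\io$ are invertible, at most one of them has negative sign.
A real torus with an $m$-nondegenerate operator, $m\ge2$, is elliptic if and only if all four
signs are positive on its components.
\end{mythm}

\section{Conceptual considerations and comparison with earlier work}\label{conc_sec}

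The equations~\eqref{SW_e} reduce to the vortex equations if $J$ is integrable, because
then $\db^2=F^{0,2}$. In general, $\db^2\al=F^{0,2}\al+\cN(\partial\al)$, where $\cN$ is a multiple
of the Nijenhuis tensor. If $J$ is integrable near a cycle, the solutions concentrating
on that cycle have $\al\neq0$ on the support of~$\cN$. We can then deform the third equation
by adding $\al^{-1}\cN(\partial\al)$ to its left-hand side. The deformed system reduces exactly
to a Kazdan--Warner equation, and its linearization is~$L_Z$. This replaces the gluing
construction of~\cite{Ta}. Since Taubes's compactness theorem is not stated for the deformed
equations, we prove the required version using \cite{PPS} and~\cite{RT}.

The general case follows by deforming~$J$. We show that the operator on a torus can always
be made translation invariant without crossing any wall. Two explicit bifurcations then
suffice to show that multiple hyperbolic tori contribute zero.

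Several ideas are borrowed. The reduction of vortex equations to \cite{KW} is due to
Bradlow~\cite{Br}. Making $J$ integrable near the curves was used by Usher~\cite{Us} for the
Donaldson--Smith invariant. Comparing local contributions by deforming isolated clusters of
curves follows Taubes~\cite{TaC} and Ionel--Parker~\cite{IP}. The local description of walls
in Proposition~\ref{tori_prp} is an easy case of~\cite{Wn}, and the admissibility rule mirrors
that of embedded contact homology~\cite{Hu}. Shibata~\cite{Sh} relates Seiberg--Witten solutions
to the energy used in Section~\ref{an_sec} by means of Taubes's estimates.

If $X=Y\sqcup\overline Y$, Real objects on $X$ are arbitrary objects on $Y$, and $L_Z$ is
complex-linear. Theorem~\ref{main_thm} then becomes Taubes's theorem $\SW=\mathrm{Gr}$ for
point constraints, under the stated hypothesis on~$A$, with a new proof. By
Theorem~\ref{tori_thm}, his generating function for a torus is always $1/(1-t)$, $1-t$, or $1+t$.
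We do not treat insertions from $H_1(X)$ or classes with $A\cdot e\le-2$.

\section{Linear operators on tori}\label{lin_sec}

Let $T$ be a real torus. If $T$ is disconnected, we work on one of its components and disregard
all reality conditions. We write this component, or $T$ itself, as $\C/\Pi$, with coordinate
$\ze=s+it$. For $\chi\colon\Pi\lra S^1$, let $N_\chi$ be the associated flat line bundle,
with fiber coordinate $z=x+iy$. If $T$ is connected, it is understood that the Real structure is
induced by $(\ze,z)\mapsto(\bar\ze+c,\bar z)$ for some constant~$c$.
For $\io\colon\Pi\lra\{\pm1\}$ and $a,b\in\R$, define an operator on $N_\io$ by
$$D_{a,b}(x+iy)=\db(x+iy)+(ax+iby)\,d\bar\ze.$$

\subsection{Normal forms}

\begin{prp}\label{tori_prp}
Fix $m\ge2$ and the complex structures on $T$ and~$N$. The $m$-nondegenerate Real operators
form an open dense set. For each path component $\cU$ of this set, either $\cU$ contains
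a complex-linear operator, or there are a Real isomorphism $N\approx N_\io$ and $a,b\in\R$
with $ab<0$ such that $D_{ua,ub}\in\cU$ for all $u\in(0,1]$.
\end{prp}

\begin{proof}
Let $\hat T=\C/m!\,\Pi$. Let $G$ be the finite group generated by its deck transformations and,
if $T$ is connected, a lift of~$\phi$. Real operators on $T$ correspond to $G$-equivariant
operators on~$\hat T$. For such an operator $D_*$, denote by $K$ and $Q$ its kernel and cokernel
on~$\hat T$. Nonzero elements of $K$ have only positive zeros, and the bundle has degree~0.
They therefore vanish nowhere, and $\dim_\R K=\dim_\R Q\le2$.

The Lyapunov--Schmidt reduction gives a smooth map $\la$ from a neighborhood of $D_*$ to
$\Hom_G(K,Q)$ with $\ker D\approx\ker\la(D)$. Its differential sends a zeroth-order term
to the induced map $K\lra Q$. Since $K$ injects into every fiber, every linear map $K\lra Q$
arises from some zeroth-order term. By averaging over~$G$, $\la$ is a submersion. The same
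argument applied to a segment from $D_*$ to a nondegenerate complex-linear operator shows that
$K\approx Q$ as representations: the equivariant index is constant along the segment.
Thus a neighborhood of $D_*$ is the product of the stratum $\la^{-1}(0)$ with a ball in
$\Hom_G(K,Q)$, and the nondegenerate operators correspond to the isomorphisms. This gives density.
It also gives the following statement, because the components of the set of isomorphisms are cones.

\smallskip\noindent$(*)$
\emph{If $D^u$, $u\in[0,1]$, is a path along which $\dim K$ is constant for $u<1$, and
$D^0\in\overline\cU$, then $D^1\in\overline\cU$.}

\smallskip\noindent
Indeed, the product structure shows that membership in $\overline\cU$ is locally constant
along a stratum.

Suppose that $\cU$ contains no complex-linear operator. The segment from an element of $\cU$
to its complex-linear part then meets a degenerate operator $D_*\in\overline\cU$.
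If $\dim K=1$, trivialize the bundle over $\hat T$ by a generator of~$K$, on which $G$
acts by signs. In this trivialization,
$$D_*(x+iy)=\db(x+iy)+y\gamma$$
for some $(0,1)$-form $\gamma$. Scaling $\gamma$ to zero gives a path of equivariant operators,
all annihilating~1 and ending with a two-dimensional kernel. By~$(*)$, applied up to the first
time the dimension jumps, we may assume that $\dim K=2$.

In this case, $K$ trivializes the underlying real bundle over~$\hat T$, and $D_*$ is the
$(0,1)$-part of the trivial connection with respect to the fiberwise complex structure~$I$.
A $G$-invariant inner product on $K$ defines a constant complex structure $I_0$, with the same
orientation and the same equivariance as~$I$. Join $I$ to $I_0$ through such structures.
The corresponding $(0,1)$-parts of the trivial connection all have kernel~$K$. After conjugating
by a path of Real bundle automorphisms, they become a path of operators on $(N,I)$.
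By~$(*)$, $\overline\cU$ contains an operator isomorphic to $\db$ on some $N_\chi$,
with $\chi$ trivial on $m!\,\Pi$.

At this operator, $K=\C$ and $Q=\C\,d\bar\ze$. The equivariant constant terms
$(\nu z+\mu\bar z)d\bar\ze$ form a slice on which $\la$ is the identity.
Here $\mu=0$ unless $\chi^2=1$, and $\nu,\mu$ are real if $T$ is connected. Hence
$\cU$ contains all small positive multiples of one such term with $|\nu|\neq|\mu|$, added to~$\db$.
If $|\mu|<|\nu|$, shrinking $\mu$ to zero produces a complex-linear element of~$\cU$, contrary
to our assumption. So $|\mu|>|\nu|$ and $\chi=\io$ takes values in $\{\pm1\}$.
If $T$ is disconnected, we can make $\nu,\mu$ real within the connected set $\{|\mu|>|\nu|\}$.
Now take $a=\nu+\mu$ and $b=\nu-\mu$.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{tori_thm}}}]
The four operators are invertible exactly when $D$ is 2-nondegenerate, and their signs are
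constant along paths of $m$-nondegenerate operators if $m\ge2$. They are all positive for
a complex-linear operator. For a small $D_{a,b}$ on $N_\io$ with $ab<0$, the twist by $\io$ has
the sign of $ab$, which is its determinant on the constants. The other three twists are small
perturbations of invertible complex-linear operators. Both claims now follow from
Proposition~\ref{tori_prp}, applied without reality conditions for the first one.
\end{proof}

\subsection{Comparison of signs}\label{comp_subs}

Suppose that a neighborhood of $\overline U_T=\{|z|\le\rho\}\subset N_\io$, with the form
$ds\wedge dt+dx\wedge dy$, is embedded in $X$ symplectically and equivariantly.
Let $k\in\{1,2\}$ be the order of~$\io$. For real $x$, let $T_x$ be the image of $\C\times\{x\}$.
If $k=2$ and $x\neq0$, this torus covers $T=T_0$ twice.

Let $H(z)$ be a function with $H(\bar z)=H(z)$, and with $H(-z)=H(z)$ if $k=2$. Put
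$$X_H=i\nabla H,\qquad \Om_H=dx\wedge dy-dH\wedge dt.$$
The almost complex structure with $\partial_s\mapsto\partial_t+X_H$ and
$\partial_x\mapsto\partial_y$ is compatible with $ds\wedge dt+\Om_H$.
The map $(\ze,z)\mapsto(\ze-H(z),z)$ carries this form to $\om$, commutes with $\phi$, and preserves
every~$T_x$. Denote by $J_H$ the resulting $\om$-compatible structure on~$\overline U_T$.
Before this change of coordinates, holomorphic graphs satisfy
$2\partial_{\bar\ze}z+\nabla H(z)=0$. Thus a real critical point $x$ of $H$ with Hessian
$\mathrm{diag}(2a,2b)$ gives a holomorphic torus $T_x$ with normal operator~$D_{a,b}$.
If $H=\theta|z-x|^2$ near~$x$, then $J_H$ is isomorphic near $T_x$ to the total space of
the holomorphic line bundle defined by $D_{\theta,\theta}$.

Fix $x_0\in(0,\rho)$. Set $(x_e,x_h)=(x_0,0)$ if $k=1$ and $(x_e,x_h)=(0,x_0)$ if $k=2$, and
write $T_e=T_{x_e}$ and $T_h=T_{x_h}$. Choose $H_0$ as above and equal to $|z-x|^2$ near
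$x=x_e,x_h$. Let $Z'$ be an admissible cycle disjoint from $\overline U_T$ and containing~$P$.
Extend $J_{\theta H_0}$ over $X$, smoothly in $\theta$, so that it is a fixed model near~$Z'$.

\begin{lmm}\label{sign_lmm}
Let $m\ge2$, $Z_0=mT_e+Z'$, and $Z_1=(m-k)T_e+T_h+Z'$.
Then $\cO(Z_0)\approx\cO(Z_1)$. If this bundle is isomorphic to $E$, then
$\sgn L_{Z_0}=\sgn L_{Z_1}$ for the structure $J_{\theta H_0}$ with any small $\theta\neq0$.
\end{lmm}

\begin{proof}
We join the two operators by a path in $\cL(E)$. First deform $\theta$ to~0. Then, in the flat
structure on $U_T$, move the divisor $(m-k)T_e+T_x$ from its limit $mT_e$ at $x=x_e$ to $x=x_h$.
Finally, deform $\theta$ back. The line bundles form a continuous family, which gives the first claim.

The cycle $Z'$ contributes nothing to the kernels and cokernels. Along the middle segment,
the preimage of the moving divisor in $\C\times\C$ is $\C\times\Delta_x$, with $\Delta_x$ of
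degree~$m$. Let $V_x$ be the space of Real principal parts along $\Delta_x$ that are invariant
under~$\io(\Pi)$. Its dimension does not depend on~$x$. The anti-invariant principal parts
form a nontrivial flat bundle over $T$ and contribute no cohomology. The kernel and cokernel
are therefore $V_x$ and $V_x\,d\bar\ze$. Multiplication by $d\bar\ze$ identifies them, and so
defines a continuous orientation $\mathfrak o_x$ of the determinant lines along this segment.

At either end, consider the map from the kernel to the cokernel induced by the $\theta$-derivative
of the operator. This is the connecting homomorphism for the first-order deformation of the
complex~\eqref{K_e}, and so it can be computed in any smoothly quasi-isomorphic family.
Along a component of multiplicity $l$ with normal bundle $N$, taking the first $l$ holomorphic Taylor
coefficients of the second entry of~\eqref{K_e} in the fiber direction gives such a
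quasi-isomorphism onto the Dolbeault complex of $N\oplus\cdots\oplus N^l$.
The operator on $N^j$ is $\db+j\theta\,d\bar\ze$. Under the identification by $d\bar\ze$,
the derivative map is thus diagonal with positive entries at both ends.

If a path of index~0 operators has an invertible derivative map $c$ at $\theta=0$, the
canonical orientations for small $\theta\neq0$ converge to the orientation defined by $c$, times
a sign depending only on the dimension of the kernel and on the sign of~$\theta$.
This follows by splitting off an invertible summand; see the Exact Triples property
in~\cite{Zi}. The canonical orientations at the two ends therefore differ from $\mathfrak o_x$
by the same sign.
\end{proof}

\section{Analysis}\label{an_sec}

Fix a smooth function $\kappa$ on $[0,\infty)$ with $0\le u\kappa(u)\le1$ everywhere and
$u\kappa(u)=1$ for $u\ge1/4$. For $\tau\in[0,1]$, replace the last equation in~\eqref{SW_e} by
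\begin{equation}\label{tau_e}
F^{0,2}+\tau\kappa(|\al|^2)\,\bar\al\,\cN(\partial\al)=\frac{\bar\al\be}{2\ep^2}.
\end{equation}
In this section, a \emph{solution} means a solution of this system, for some $\tau$ and~$\ep$.
The system is gauge invariant and Real, and its gauge-fixed linearization still lies in~$\cL(E)$.
Bounds on $\psi$ in $L^\infty$ and on $F$ in $L^2$ give interior bounds on all derivatives
in a local Coulomb gauge. Indeed, the Dirac equation gives $\psi\in L^4_1$, then $F^+\in L^4$,
then the connection is in $L^4_1$, and the usual iteration applies.

\subsection{Compactness}

Put $w=1-|\al|^2$, $f=iF$, and $\vartheta=\Im(\bar\al\nabla\al)$. Define
\begin{gather*}
\Ups=f+d\vartheta,\qquad e=|\nabla\al|^2+\ep^2|f|^2+\frac{w^2}{4\ep^2},\\
\fd=2|\db\al|^2+\Big(\ep\Lambda f-\frac{w}{2\ep}\Big)^2+4\ep^2|F^{0,2}|^2.
\end{gather*}
We have $\Ups(v,v')=2\Im(\overline{\nabla_v\al}\,\nabla_{v'}\al)+wf(v,v')$, and hence
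$\Lambda\Ups=|\partial\al|^2-|\db\al|^2+w\Lambda f$. Along with
$(|f|^2-(\Lambda f)^2)\vol=4|F^{0,2}|^2\vol-f\wedge f$, this gives
\begin{equation}\label{bog_e}
|\Ups|\le e,\qquad e\,\vol=\Ups\wedge\om-\ep^2f\wedge f+\fd\,\vol .
\end{equation}
On the set where $\al\neq0$,
\begin{equation}\label{exact_e}
\Ups=-d\big(w\vartheta/|\al|^2\big).
\end{equation}
We write $\Delta=-d^*d$ on functions. The constants $C$ below are uniform for $J$ in a compact
family and $\tau\in[0,1]$.

\begin{lmm}\label{bound_lmm}
For small $\ep$, every solution satisfies
$|\psi|^2\le1+C\ep^2$, $\int e\le C$, and $\int\fd\le C\ep^2$.
\end{lmm}

\begin{proof}
On an almost K\"ahler manifold, $\sqrt2(\db+\db^*)$ is the spin$^c$ Dirac operator.
The curvature term in its Weitzenb\"ock formula, paired with $\psi$, is
$-\Lambda f(|\al|^2-|\be|^2)+4\Re\langle F^{0,2}\al,\be\rangle+O(|\psi|^2)$.
Since $\kappa(|\al|^2)|\al|^2\le1$, the equations give
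$$\tfrac12\Delta|\psi|^2\ge|\nabla\psi|^2+\frac{|\psi|^4-|\psi|^2}{2\ep^2}
-C|\psi|\big(|\nabla\psi|+|\psi|\big).$$
The first bound follows from the maximum principle. Next, pairing the Dirac equation with
$\db\al$ and using~\eqref{tau_e} gives, with $L^2$-norms,
\begin{equation}\label{int_e}
\|\db\al\|^2+\frac{\|\al\be\|^2}{2\ep^2}
=-\Re\big\langle(1-\tau\kappa(|\al|^2)|\al|^2)\,\cN(\partial\al),\be\big\rangle
\le C\|\nabla\al\|\,\|\be\|.
\end{equation}
For a section $\sigma$ of any Hermitian line bundle with a unitary connection,
$\|\partial\sigma\|^2-\|\db\sigma\|^2=\int i\Lambda F|\sigma|^2$, since $d\om=0$.
Applying this to $\be$ as a section of $\Lambda^{0,2}\otimes E$, we obtain
$$\|\db\al\|^2=\|\db^*\be\|^2\ge\int\Lambda f\,|\be|^2-C\|\be\|^2
\ge\frac{\|\be\|^2-\|\al\be\|^2}{2\ep^2}-C\|\be\|^2.$$
Combining this with~\eqref{int_e} gives $\|\be\|\le C\ep^2\|\nabla\al\|$ and
$\|\db\al\|^2\le C\ep^2\|\nabla\al\|^2$. By the equations and the bound on~$\psi$,
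$\fd\le C(|\db\al|^2+\ep^{-2}|\be|^2+\ep^2|\nabla\al|^2)$. Hence $\int\fd\le C\ep^2\int e$.
Finally, by~\eqref{bog_e},
$\int e=2\pi\om(A)-4\pi^2\ep^2A\cdot A+\int\fd$.
\end{proof}

We use two results from geometric measure theory. By \cite[Theorem~1.2(i)]{PPS}, if smooth
pairs $(\al_n,\nabla_n)$ on a Hermitian line bundle over a closed oriented manifold satisfy
$|\al_n|\le1$ and $\int e_n\le C$, with $\ep_n\to0$, then a subsequence of $\Ups_n/2\pi$
converges as currents to an integral cycle dual to the first Chern class.
By the main theorem of \cite{RT}, an integral 2-cycle calibrated by $\om$ in a closed
almost K\"ahler manifold is a finite sum of $J$-holomorphic curves.

\begin{lmm}\label{loc_lmm}
Consider pairs $(\al_n,\nabla_n)$ on the ball $B_4\subset\R^4$, with smoothly convergent almost
K\"ahler structures. Suppose that $\ep_n\to0$, $|\al_n|\le1+C\ep_n^2$, $\int e_n\le C$, and
$\int\fd_n\to0$. Along a subsequence, $\Ups_n\to2\pi\Gamma$ and $e_n\vol\to2\pi\|\Gamma\|$
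on~$B_2$, where $\Gamma$ is an integral current without boundary in $B_2$, calibrated by
the limiting symplectic form.
\end{lmm}

\begin{proof}
Dividing $\al_n$ by $1+C\ep_n^2$ keeps the energy bounded and does not change the limit of~$\Ups_n$.
Pull the pairs back by the projection $S^4\lra\overline B_r$ of a round sphere onto a ball.
The energy of the pullback is at most $C\int_{B_r}e_n\,(r-|x|)^{-1/2}$, whose average over
$r\in[2,3]$ is bounded. Choosing suitable convergent radii $r_n$ and applying \cite{PPS}
on $S^4$, we obtain~$\Gamma$.

The forms $f_n=\Ups_n-d\vartheta_n$ are bounded as distributions. The closed forms $\ep_nf_n$
are bounded in~$L^2$ and thus converge weakly to zero. By the div--curl lemma,
$\ep_n^2f_n\wedge f_n\to0$ as distributions. By~\eqref{bog_e}, the limiting energy measure $\nu$
therefore equals $2\pi\Gamma\wedge\om$ and dominates $2\pi\|\Gamma\|$.
Wirtinger's inequality gives $\Gamma\wedge\om\le\|\Gamma\|$, so equality holds.
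\end{proof}

\begin{prp}\label{comp_prp}
Consider solutions with $\al_n|_P=0$, $\ep_n\to0$, $J_n\to J$, and any $\tau_n\in[0,1]$.
Along a subsequence, $\Ups_n\to2\pi Z$ for some $Z\in\cZ(J)$, and $|\al_n|\to1$ uniformly
on compact subsets of the complement of~$Z$.
\end{prp}

\begin{proof}
Lemmas~\ref{bound_lmm} and~\ref{loc_lmm}, with \cite{PPS,RT}, give a $\phi$-invariant $J$-holomorphic
cycle $Z$ in the class~$A$ such that $\Ups_n\to2\pi Z$ and $e_n\vol\to2\pi\|Z\|$.
It remains to show that $|\al_n(p_n)|\to1$ whenever $p_n\to p\notin Z$;
this also implies that $P\subset Z$.

Let $\Theta_n(r)=r^{-2}\int_{B_r(p_n)}e_n$. For a fixed small $r_0$, $\Theta_n(r_0)\to0$.
Let $r_n\in(0,r_0]$ be the largest radius with $\Theta_n(r_n)=1$, or 0 if there is none;
then $r_n\to0$. Suppose that $r_n/\ep_n\to\infty$ along a subsequence.
After dilating by $1/r_n$, the parameter becomes $\ep_n/r_n$, the integral of $\fd_n$ is at most
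$C\ep_n^2/r_n^2$, and the energy on $B_R$ is at most $R^2$ for $R\ge1$, with equality at $R=1$.
Lemma~\ref{loc_lmm} gives a calibrated current $\Gamma$ in the flat ball $B_2$ whose support meets
$\overline B_1$ and which satisfies $2\pi\|\Gamma\|(B_2)\le4$. This contradicts the monotonicity
formula, which gives $\|\Gamma\|(B_2)\ge\pi$.

Thus $r_n/\ep_n$ is bounded. After dilating by $1/\ep_n$, the tensor $\cN$ tends to zero, and a
subsequence converges smoothly modulo gauge to a solution of~\eqref{SW_e} on flat $\C^2$ with
$\ep=1$, $|\psi|\le1$, and $\int_{B_R}e\le R^2$ for large~$R$. Applying $\db$ to the Dirac
equation gives $\nabla^*\nabla\be+\frac12(1+|\psi|^2)\be=0$. The bounded function $|\be|^2$
thus satisfies $\Delta|\be|^2\ge|\be|^2$ and vanishes. So $\al$ is holomorphic, is not identically
zero, and satisfies $\nabla^*\nabla\al=w\al/2$. It follows that
$$0\le w=w^2+2|\nabla\al|^2+\Delta w\le4e+\Delta w.$$
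Integrating against a cutoff function and using the Cauchy--Schwarz inequality, we obtain
$\int_{B_R}w\le16R^2+CR$. Let $v=-\log|\al|^2\ge0$ and let $S$ be the zero divisor of~$\al$.
By the Poincar\'e--Lelong formula, $\Delta v=w-4\pi\|S\|$.

If $S\neq\emptyset$, then $\|S\|(B_R)\ge\pi(R-C)^2$. Since $4\pi^2>16$, the spherical means of $v$
then tend to $-\infty$, which is impossible. So $S=\emptyset$, and the smooth subharmonic function
$v\ge0$ has spherical means $O(\log R)$. Hence $v=O(\log(2+|x|))$. For small $u>0$, the function
$v-u|x|^2$ attains its maximum, at a point where $1-\exp(-v)=\Delta v\le8u$.
Letting $u\to0$ gives $v=0$. Thus $|\al|=1$.
\end{proof}

\subsection{Local counts}

Let $U\subset X$ be a $\phi$-invariant open set with smooth boundary, and let $B\in H_2(U;\R)$.
Denote by $\cZ(U,B;J)\subset\cZ(J)$ the set of cycles supported in $\overline U$ and
representing~$B$ there. The pair $(U,B)$ is \emph{isolating} for $J$ if none of these cycles
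meets~$\partial U$. Let $\cW(U,B)$ be the open set of configurations with $\psi\neq0$ such that
$|\al|>1/2$ on $X-U$ and the relative Euler class of $\al$ is dual to~$B$.

Suppose that the solutions in Proposition~\ref{comp_prp} lie in the closure of $\cW(U,B)$.
Since $w_n\to0$ and $\vartheta_n$ is bounded in~$L^2$, \eqref{exact_e} shows that $Z\subset\overline U$.
Pairing $\Ups_n$ with a closed form defined near $\overline U$, multiplied by a cutoff function
equal to~1 near $\overline U$, shows in the same way that $Z$ represents~$B$.
If $(U,B)$ is isolating, then $Z\subset U$, and so $|\al_n|\to1$ on $X-U$.
Also $\psi_n\neq0$, since $w_n\to0$.

For small $\ep$, the solutions in $\cW(U,B)$ with $\al|_P=0$ therefore form a compact set modulo
the Real gauge group, which acts freely. Let $n(U,B;J)$ be their signed count, that is, the
degree of the corresponding Fredholm section of index~0. It has the following properties.

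\medskip\noindent{\bf\emph{Homotopy.}}
The count is independent of $\tau$ and of small~$\ep$. It is constant along any compact path
in $\cJ$ for which $(U,B)$ remains isolating. This holds because the preceding argument excludes
boundary solutions uniformly in the parameters.

\medskip\noindent{\bf\emph{Additivity.}}
If $\cZ(U,B;J)$ is the disjoint union of finitely many sets $\cZ(U_j,B_j;J)$, with $(U_j,B_j)$
isolating and $U_j\subset U$, then $n(U,B;J)=\sum_jn(U_j,B_j;J)$. An empty union gives~0.
Indeed, by Proposition~\ref{comp_prp} and the preceding argument, for small $\ep$ every solution
in $\cW(U,B)$ lies in exactly one of the sets $\cW(U_j,B_j)$.

\medskip\noindent{\bf\emph{Normalization.}}
By definition, $n(X,A;J)=\SW_\phi(E,P)$.

\subsection{The integrable case}

\begin{prp}\label{base_prp}
Let $J_0$ be a model for an admissible cycle $Z$. Suppose that $(U,B)$ is isolating, $U$ is a
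tubular neighborhood of~$Z$, $J_0$ is integrable near $\overline U$, and $\cZ(U,B;J_0)=\{Z\}$.
Then $n(U,B;J_0)=\sgn L_Z$ if $\cO(Z)\approx E$, and $n(U,B;J_0)=0$ otherwise.
\end{prp}

\begin{proof}
Take $\tau=1$. For a solution in $\cW(U,B)$, $\kappa(|\al|^2)|\al|^2=1$ on the support of~$\cN$.
By~\eqref{int_e}, $\db\al=0$ and $\al\be=0$. Hence $F^{0,2}=0$ on $U$, and $\al$ is holomorphic
there. As $\al\neq0$ on $X-U$, it is nonzero on a dense set, and so $\be=0$.
The zero divisor of $\al$ belongs to $\cZ(U,B;J_0)$ and thus equals~$Z$.
Consequently, $\al$ determines a Real isomorphism $\cO(Z)\approx E$ that takes $s$ to $\al$
and intertwines the operators~$\db$.

Suppose that $\cO(Z)\approx E$. Choose an invariant metric $h$ on $\cO(Z)$ with $|s|_h^2\le3/4$
everywhere and $|s|_h^2>1/4$ on $X-U$. Gauge equivalence classes of solutions correspond to
invariant metrics $\exp(u)h$, with their Chern connections, such that $|s|>1/2$ on $X-U$ and
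\begin{equation}\label{KW_e}
-\Delta u+\ep^{-2}|s|_h^2\exp(u)=\ep^{-2}-2i\Lambda F_h.
\end{equation}
Here \eqref{tau_e} holds automatically, since $\db^2s=0$. For small $\ep$, the right-hand side
of~\eqref{KW_e} exceeds $3/(4\ep^2)$. This equation has a unique solution by \cite{KW},
in the form used in~\cite{Br}: $-\Delta u+p\exp(u)=q$ is uniquely solvable on a closed connected
manifold if $p\ge0$, $p\not\equiv0$, and $\int q>0$. By uniqueness, $u$ is $\phi$-invariant.
Evaluating~\eqref{KW_e} at a minimum shows that $u\ge0$, so $|s|>1/2$ on $X-U$.
There is thus exactly one solution in $\cW(U,B)$.

Let $x$ be the $(0,1)$-part of a variation of the connection, and let $y$ and $b$ be variations
of $\al$ and~$\be$. The linearized Dirac equation has left-hand side $sx+\db y+\db^*b$.
The left-hand side of~\eqref{tau_e} is $\al^{-1}\db^2\al$ near the support of $\cN$ and
$F^{0,2}$ elsewhere. Since $\db s=0$, this equation linearizes to
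$$\db x+s^{-1}\db^2y-\bar sb/(2\ep^2)=0.$$
The identity $\db^*x=-i\Lambda\partial x$ holds because $d\om=0$. By this identity, half of
the linearized second equation in~\eqref{SW_e} is the real part of
$$-\db^*x+\bar sy/(2\ep^2)=0,$$
whose imaginary part is a gauge-fixing condition. After changing the sign of the $(0,2)$-equation,
these expressions are the components of $\de+\de^*$ for~\eqref{K_e}, with the metric on $E$
multiplied by $1/(2\ep^2)$. The linearization is thus the invertible operator~$L_Z$.
\end{proof}

\section{Deformations}\label{dfm_sec}

Let $C$ be a real curve. The structures $J\in\cJ$ making $C$ holomorphic surject onto $\cC(C)$.
Paths in $\cC(C)$ lift, with $J$ unchanged outside any given neighborhood of~$C$, and the fibers
are connected. Indeed, once $J$ is fixed along~$C$, the Cayley transform identifies these
structures with a convex set. The operator $D$ depends affinely on the normal derivative along $C$
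of the $\Hom(TC,N)$-component of this transform, which can be prescribed freely.
We use this fact without further comment.

\subsection{Isolated cycles}

\begin{lmm}\label{isol_lmm}
Let $Z=\sum m_iC_i\in\cZ(J)$ be a sum of disjoint real curves whose components with $m_i>1$ are
$m_i$-nondegenerate tori. Let $U$ be a sufficiently thin tubular neighborhood of $Z$, and let $J'$
be close to $J$ and keep these tori holomorphic. Then every cycle in $\cZ(U,[Z];J')$ consists of these
tori, with the same multiplicities, and of $C^1$-small graphs over the other components.
\end{lmm}

\begin{proof}
Consider $J_n\to J$ and cycles in shrinking neighborhoods. Near a component with $m_i=1$, they
converge to $C_i$ as currents and in area. They are minimal surfaces, so Allard's regularity
theorem~\cite{Al} shows that they are graphs converging smoothly to~$C_i$.

Near a torus $T$ with multiplicity $m>1$, an irreducible component $S_n\neq T$ has class $l[T]$ with
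$1\le l\le m$. It has arithmetic genus one by adjunction and maps to $T$ with nonzero degree,
so it is an embedded torus. The neighborhood is aspherical. By Gromov compactness, a subsequence
of the $S_n$ therefore converges smoothly to an unbranched degree~$l$ cover of~$T$.
So $S_n$ is the graph of a small nonzero section over this cover. After normalization, these
sections converge to a nonzero element of the kernel of the pulled-back operator.
This contradicts $m$-nondegeneracy, as every sublattice of index at most $m$ contains $m!\,\Pi$.
\end{proof}

If $Z$ is nondegenerate, Lemma~\ref{isol_lmm} and the implicit function theorem show that
$(U,[Z])$ is isolating and contains exactly one cycle, for $J$ and for all such~$J'$.
We define $n(Z,J)=n(U,[Z];J)$. By Additivity, this does not depend on the thin neighborhood~$U$.
By Homotopy, it is constant in continuous families of nondegenerate pairs $(Z,J)$ in which
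the multiple components stay fixed.

\begin{lmm}\label{gen_lmm}
Under the hypothesis of Theorem~\ref{main_thm}, for generic $J\in\cJ$ every element of $\cZ(J)$
is nondegenerate. In particular, $\cZ(J)$ is finite.
\end{lmm}

\begin{proof}
The transversality theorem for simple curves with point constraints \cite[Chapter~3]{MS} holds
in~$\cJ$. One perturbs $J$ near an injective point $q$ and its conjugate, where $q\neq\phi(q)$
for an invariant curve and $\phi(q)$ is off the curve otherwise. Thus, for generic~$J$,
an irreducible curve in a class $B$ passes through at most $d(B)-\de$ points of~$P$, where $\de\ge0$
is the difference between its arithmetic and geometric genera. This applies to invariant and
non-invariant curves alike, and these curves are regular. In particular, $d(B)\ge\de$.
By adjunction, $B^2<0$ only for embedded spheres with $B^2=-1$.

Write $Z\in\cZ(J)$ as a sum of distinct irreducible curves with classes $B_i$ and
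multiplicities~$m_i$. Then $d(A)\le\sum(d(B_i)-\de_i)$. On the other hand,
\begin{align*}
d(A)=\sum_im_id(B_i)&+\frac12\sum_{B_i^2=-1}m_i(A\cdot B_i+1)\\
&+\frac12\sum_{B_i^2\ge0}m_i\Big((m_i-1)B_i^2+\sum_{j\neq i}m_jB_i\cdot B_j\Big),
\end{align*}
and all terms are nonnegative. So every component is embedded and contains exactly $d(B_i)$ points
of~$P$. A component with $B_i^2\ge0$ is disjoint from the others, and if $m_i>1$ it is a torus of
square zero. A component with $B_i^2=-1$ satisfies $m_i=1+\sum_{j\neq i}m_jB_i\cdot B_j$.
Two such spheres cannot meet, since each multiplicity would exceed the other. Hence $m_i=1$ for these.
Regularity now gives the nondegeneracy of the components with $m_i=1$.

A regular real torus persists as $J$ varies, and its operator can be varied arbitrarily.
By Proposition~\ref{tori_prp}, the nearby $J$ for which it fails to be $m$-nondegenerate form
a closed nowhere dense set. Countably many such neighborhoods cover all regular pairs, so
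generically all real tori are $m$-nondegenerate for all~$m$. Finiteness follows from
Lemma~\ref{isol_lmm} and the compactness of~$\cZ(J)$.
\end{proof}

\subsection{Admissible cycles}

\begin{prp}\label{adm_prp}
If $Z\in\cZ(J)$ is admissible, then $n(Z,J)=\sgn(Z,J)$ for every choice of model.
\end{prp}

\begin{proof}
Join $J$ to the model $J_0$ by a path $J_u$ keeping $Z$ holomorphic and changing the operators one
component at a time. The operators on the multiple tori can be kept nondegenerate.
On each other component, we can arrange that the constrained Real operator degenerates only
at finitely many times, transversally and with one-dimensional kernel. (By unique continuation,
zeroth-order perturbations applied to one kernel element fill out the cokernel, so larger kernels
occur in codimension at least two.) In view of Proposition~\ref{base_prp} and~\eqref{sign_e},
it suffices to show that $n(Z,J_u)$ changes sign at each such time, say $u=0$ on the component~$C$.

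By Lemma~\ref{isol_lmm} and the Lyapunov--Schmidt reduction, the nearby cycles correspond to the zeros
of a function $g(u,x)$, where $x\in\R$ is a coordinate on the kernel. It satisfies
$$g(u,0)=0,\qquad \partial_xg(0,0)=0,\qquad\partial_u\partial_xg(0,0)\neq0.$$
Choose $q\in C-P$ with $q\neq\phi(q)$ at which generators of the kernel and cokernel are both nonzero.
Modify $J_u$ near $q$ and $\phi(q)$ by a term vanishing to second order along $C$ so that
$\partial_x^2g(0,0)\neq0$. This changes neither the operators nor $n(Z,J_u)$ for $u\neq0$.
Add a parameter $\la$, multiplying a perturbation near $q$ and $\phi(q)$ that does not vanish
on~$C$, so that $\partial_\la g\neq0$ at the origin.

The zero set of $g(u,\la,x)$ is then a smooth surface. Near the origin, its nondegenerate points
form two connected regions $\{\pm\partial_xg>0\}$, on which $n$ takes constant values~$n_\pm$.
The points $(u,0,0)$ with $u>0$ and $u<0$ lie in different regions. For $u=0$, there is one zero
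in each region for small $\la$ of one sign, and there is no zero for the other sign.
Homotopy and Additivity give $n_++n_-=0$.
\end{proof}

\subsection{Multiple hyperbolic tori}

\begin{prp}\label{hyp_prp}
If $Z\in\cZ(J)$ is nondegenerate and not admissible, then $n(Z,J)=0$.
\end{prp}

\begin{proof}
We use induction on the sum of the multiplicities of the hyperbolic tori with $m_i>1$.
Write $Z=mT+Z'$, with $T$ hyperbolic and $m\ge2$. By Proposition~\ref{tori_prp}, we can deform
the operator on $T$ to an arbitrarily small $D_{a,b}$ on some $N_\io$, with $ab<0$, without changing
$n(Z,J)$. An equivariant isotopy of $T$ and a positive rescaling of the frames of $N$ do not affect
nondegeneracy, so we may assume that $\om$ restricts to the flat area forms on $T$ and~$N_\io$.
The equivariant symplectic neighborhood theorem then places us in the setting of
Subsection~\ref{comp_subs}, with $\overline U_T$ disjoint from~$Z'$. We fix $\rho$ and $x_0$,
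and then take $a$ and $b$ small.

Consider the functions
\begin{alignat*}{3}
H_\la&=a\Big(x^2-\frac{2x^3}{3x_0}-\la x_0x\Big)+by^2,&\qquad&\la\in[0,1],&\qquad&\text{if }k=1;\\
H_\la&=a\Big(\frac{x^4}{2x_0^2}+\la x^2\Big)+by^2,&&\la\in[-1,1],&&\text{if }k=2.
\end{alignat*}
Extend $J_{H_\la}$ to a path in $\cJ$ equal to $J$ near~$Z'$. We first determine the curves in
$\overline U_T$ of degree at most~$m$ over~$T$, in the coordinates before the shift by~$H_\la$.
The form $\Om_{H_\la}$ is exact, with primitive $\frac12(x\,dy-y\,dx)-H_\la\,dt$. It is nonnegative on
complex lines and vanishes only on those spanned by $\partial_s$ and $\partial_t+X_{H_\la}$.
Every closed irreducible curve is therefore a leaf of this plane field. It comes from an orbit
of $X_{H_\la}$ whose period is bounded in terms of $m$ and~$\Pi$. A nonconstant periodic orbit of
a vector field with Lipschitz constant $\ell$ has period at least $2\pi/\ell$ by~\cite{Yo}.
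For small $a,b$, the curves are thus exactly the tori $T_x$ with $x$ a critical point of~$H_\la$.

All critical points lie in $[-x_0,x_0]$. So the union of $U_T$ with a thin neighborhood of $Z'$,
with the class $[Z]$, is isolating for all~$\la$. At $\la=0$ for $k=1$, and at $\la=-1$ for $k=2$,
there are exactly two tori. These are $T_e$, with operator $D_{-a,b}$, and $T_h$, with operator
$D_{a,b}$ or $D_{2a,b}$. The first is elliptic and the second is hyperbolic. For this value of~$\la$,
put
$$n_j=n\big((m-kj)T_e+jT_h+Z',\,J_{H_\la}\big),\qquad 0\le j\le m/k.$$
At $\la=1$, there is no torus if $k=1$; if $k=2$, the only torus is $T$, with operator $D_{a,b}$.
Homotopy and Additivity give
$$\sum_{j=0}^{m}n_j=0\quad\text{if }k=1,\qquad\qquad
\sum_{j=0}^{\lfloor m/2\rfloor}n_j=n(Z,J)\quad\text{if }k=2.$$
If $k=1$, then $T_h=T$ and $n_m=n(Z,J)$. By induction, $n_j=0$ for $2\le j<m$.
In both cases, it follows that $n(Z,J)=\pm(n_0+n_1)$.

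If $Z'$ is not admissible, $n_0=n_1=0$ by induction. Otherwise, Proposition~\ref{adm_prp} computes both
numbers. Use the model $J_{\theta H_0}$ of Lemma~\ref{sign_lmm}, with $\theta$ small and of the same
sign as~$b$. If the associated line bundle is not $E$, both numbers vanish. If it is $E$, the factors
$\sgn L_Z$ in~\eqref{sign_e} agree by Lemma~\ref{sign_lmm}, and so do the factors from~$Z'$.
The segment from $D_{-a,b}$ to $D_{\theta,\theta}$ consists of nondegenerate operators.
The segment from the operator of $T_h$ to $D_{\theta,\theta}$ degenerates exactly once,
transversally, with kernel spanned by the Real section~1. Thus $n_1=-n_0$, and $n(Z,J)=0$.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{main_thm}}}]
Take $J$ as in Lemma~\ref{gen_lmm}. By Normalization and Additivity,
$$\SW_\phi(E,P)=\sum_{Z\in\cZ(J)}n(Z,J).$$
By Proposition~\ref{hyp_prp}, only admissible cycles contribute. By Proposition~\ref{adm_prp},
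each contributes $\sgn(Z,J)$. Since $n(Z,J)$ is defined without a model, so is this sign.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Al} W.~Allard, {\it On the first variation of a varifold},
Ann.~of Math.~95 (1972), 417--491.
\bibitem{Ba} D.~Baraglia, {\it Exotic embedded surfaces and involutions from Real
Seiberg--Witten theory}, arXiv:2504.00281.
\bibitem{Br} S.~Bradlow, {\it Vortices in holomorphic line bundles over closed K\"ahler manifolds},
Comm.~Math.~Phys.~135 (1990), 1--17.
\bibitem{Ga} D.~Gayet, {\it Invariants de Seiberg--Witten et courbes r\'eelles}, arXiv:math/0404556.
\bibitem{GZ} P.~Georgieva and A.~Zinger, {\it Real Gromov--Witten theory in all genera and real
enumerative geometry: construction}, Ann.~of Math.~188 (2018), 685--752.
\bibitem{Hu} M.~Hutchings, {\it Lecture notes on embedded contact homology}, in Contact and
Symplectic Topology, Bolyai Soc.~Math.~Stud.~26 (2014), 389--484.
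\bibitem{IP} E.~Ionel and T.~Parker, {\it The Gopakumar--Vafa formula for symplectic manifolds},
Ann.~of Math.~187 (2018), 1--64.
\bibitem{JT} W.~Jo and S.~Tagliente, {\it Exotic involutions on irreducible 4-manifolds from Real
Seiberg--Witten theory}, arXiv:2610.40802.
\bibitem{KW} J.~Kazdan and F.~Warner, {\it Curvature functions for compact 2-manifolds},
Ann.~of Math.~99 (1974), 14--47.
\bibitem{MS} D.~McDuff and D.~Salamon, {\it $J$-Holomorphic Curves and Symplectic Topology},
2nd ed., AMS, 2012.
\bibitem{Mi} J.~Miyazawa, {\it A gauge theoretic invariant of embedded surfaces in 4-manifolds
and exotic $P^2$-knots}, preprint, 2023.
\bibitem{PPS} D.~Parise, A.~Pigati, and D.~Stern, {\it Convergence of the self-dual
$U(1)$-Yang--Mills--Higgs energies to the $(n-2)$-area functional},
Comm.~Pure Appl.~Math.~77 (2024); arXiv:2103.14615.
\bibitem{RT} T.~Rivi\`ere and G.~Tian, {\it The singular set of 1-1 integral currents},
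Ann.~of Math.~169 (2009), 741--794.
\bibitem{Sh} T.~Shibata, {\it Symplectic capacities and Weyl laws from Abelian--Higgs min--max theory},
arXiv:2610.34062.
\bibitem{TaC} C.~Taubes, {\it Counting pseudo-holomorphic submanifolds in dimension 4},
J.~Differential Geom.~44 (1996), 818--893.
\bibitem{Ta} C.~Taubes, {\it Seiberg--Witten and Gromov Invariants for Symplectic 4-Manifolds},
International Press, 2000.
\bibitem{TW} G.~Tian and S.~Wang, {\it Orientability and real Seiberg--Witten invariants},
Internat.~J.~Math.~20 (2009); arXiv:0905.0280.
\bibitem{Us} M.~Usher, {\it The Gromov invariant and the Donaldson--Smith standard surface count},
Geom.~Topol.~8 (2004), 565--610.
\bibitem{We} J.-Y.~Welschinger, {\it Invariants of real symplectic 4-manifolds and lower bounds in
real enumerative geometry}, Invent.~Math.~162 (2005), 195--234.
\bibitem{Wn} C.~Wendl, {\it Transversality and super-rigidity for multiply covered holomorphic curves},
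Ann.~of Math.~198 (2023), 93--230.
\bibitem{Yo} J.~Yorke, {\it Periods of periodic solutions and the Lipschitz constant},
Proc.~Amer.~Math.~Soc.~22 (1969), 509--512.
\bibitem{Zi} A.~Zinger, {\it The determinant line bundle for Fredholm operators: construction,
properties, and classification}, Math.~Scand.~118 (2016), 203--268.
\end{thebibliography}
\end{document}
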